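# Nonlinear asymptotic stability of viscous Lane–Emden stars without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the three-dimensional Navier–Stokes–Poisson equations with a physical vacuum free boundary, adiabatic exponent $\gamma>4/3$, and viscosities proportional to $\rho^\theta$, $0\le\theta\le1$. We prove that small perturbations of a Lane–Emden star, with no symmetry, give unique global solutions that converge to uniformly rotating stars. If the angular momentum is zero, the limit is the Lane–Emden star itself.

## 1. Introduction

### 1.1 The problem

A viscous gaseous star occupying a domain $D(t)$ that moves with the fluid satisfies
$$\rho_t+\operatorname{div}(\rho u)=0,\qquad \rho(u_t+u\cdot\nabla u)+\nabla p=\operatorname{div}(\rho^\theta\mathbb S(\nabla u))+\rho\nabla\Gamma*\rho .\tag{1.1}$$
The density is positive in $D(t)$. The density and the normal stress vanish on $\partial D(t)$. Here $\Gamma(y)=\mathsf G/|y|$, the pressure $p$ is proportional to $\rho^\gamma$, and
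$$\mathbb S(\nabla u)=\nu_1\big(\nabla u+\nabla u^T-\tfrac23\operatorname{div}u\,I\big)+\nu_2\operatorname{div}u\,I .$$
We assume $\nu_1,\nu_2>0$, $\gamma>4/3$ and $0\le\theta\le1$, and put
$$\alpha=\tfrac1{\gamma-1}\in(0,3),\qquad b=\alpha\theta\in[0,\alpha],\qquad \kappa=\alpha+1-b\in[1,4).$$

Fix a Lane–Emden star, that is, a static radial solution. Choose units so that it occupies the unit ball $B$ and $p=P(\rho^{1/\alpha})$, where $P(h)=h^{\alpha+1}/(\alpha+1)$. Write $r=|x|$, $s=1-r$, $n=x/r$. The density of the star is $\bar\rho=w^\alpha$, where $w=\Gamma*\bar\rho-\text{const}$. The function $w\in C^2(\bar B)$ is smooth in $B$, satisfies $w\approx s$, and has $w'(r)<0$ for $0<r\le1$.

### 1.2 Previous results

Luo, Xin and Zeng proved asymptotic stability under **spherically symmetric** perturbations for $4/3<\gamma<2$, with $\theta=0$ [2] and with $0<\theta\le\gamma/2$ [3]. The constant viscosity result was extended to general pressure laws, including all $\gamma>4/3$, in [4, 5], again with spherical symmetry. For $6/5<\gamma<4/3$ the star is unstable [6]. The recent vacuum free boundary results [7, 8, 9] for degenerate viscosity are also spherically symmetric.

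Without spherical symmetry, the following are known:

- local well-posedness for Navier–Stokes with a vacuum boundary [10];
- linear stability criteria for stars [11, 12];
- stability of inviscid stars, conditional on global existence [13];
- results for viscous free boundaries on which the density stays positive [14, 15];
- stability of expanding inviscid stars [16].

To my knowledge, global well-posedness and asymptotic stability for (1.1) near a Lane–Emden star were open for non-radial data, for every $\gamma>4/3$ and every $\theta$.

### 1.3 The result

Let $X(t,\cdot):B\to D(t)$ be the flow, labelled so that $\rho(t,X)\det\nabla X=\bar\rho$. Put
$$J=\det\nabla X,\quad A=J(\nabla X)^{-T},\quad W=wJ^{-1/\alpha},\quad \mathbb T=J^{-\theta}\,\mathbb S\big(\nabla X_t(\nabla X)^{-1}\big)A .$$
Then (1.1) becomes
$$\bar\rho X_{tt}=\operatorname{div}\big(w^b\mathbb T-P(W)A\big)+\bar\rho\,g_X,\qquad g_X(x)=\int_B\nabla\Gamma(X(x)-X(x'))\bar\rho(x')\,dx'.\tag{1.2}$$
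Equations are understood in $\mathcal D'(\mathbb R^3)$, with all functions extended by zero outside $B$ before the divergence is taken. This encodes the stress-free condition.

Let $R_i=(\mathbf e_i\times x)\cdot\nabla$. Fix a radial $\chi_0\in C_c^\infty(B_{7/8})$ equal to $1$ on $B_{3/4}$. Let $Z$ denote any of the fields $R_i$, $\chi_0\partial_i$, and let $Z^I$, $R^I$ denote products of $|I|$ fields. Define
$$\|f\|_j^2=\sum_{|I|\le j}\int_Bw^b|Z^If|^2,\qquad \|f\|_{V^j}^2=\|f\|_j^2+\|\nabla f\|_j^2,\qquad V=V^0,\qquad \mathcal H=L^2(\bar\rho\,dx),$$
$$\langle f\rangle_j(r)=\|f(r\,\cdot)\|_{H^j(S^2)},\qquad \langle f\rangle=\langle f\rangle_4,\qquad |f|_*=\operatorname*{ess\,sup}_{0<r<1}\langle f\rangle(r).$$
The norms of $V_R$ and $\mathcal H_R$ are the square sums of the $V$ and $\mathcal H$ norms of $R^If$, $|I|\le4$. Fix $N=200$.

A *solution on $[0,T]$* is a uniformly bi-Lipschitz $X$ that satisfies (1.2) and
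$$X_t\in L^2(0,T;V^N),\qquad |\nabla X_t|_*\in L^2(0,T),\qquad X_{tt}\in L^2(0,T;V_R)\cap C([0,T];\mathcal H_R).$$
Given $(X,X_t)(0)=(X_0,X_1)$, let $X_2$ be the initial acceleration determined by (1.2), and set
$$\varepsilon=\|X_0-x\|_{V^N}+\|X_1\|_{V^N}+|\nabla X_0-I|_*+|\nabla X_1|_*+\|X_2\|_{\mathcal H_R}.$$
Finiteness of the last term is the usual compatibility condition, as in [3]. It holds, for example, for smooth data whose velocity is a rigid motion near the boundary. By Galilean invariance we assume $\int\bar\rho X_0=\int\bar\rho X_1=0$.

**Theorem.** *If $\varepsilon$ is small enough, (1.2) has a unique global solution. There are rotations $Q(t)$, with $Q(0)=I$ and $Q'y=Q(\Omega\times y)$, such that $\eta=Q^TX$ has the following properties.*

1. *For all $t$, $|\nabla\eta-I|_*+|\Omega|\le C\varepsilon$. In particular $\rho^{\gamma-1}\approx\operatorname{dist}(\cdot,\partial D(t))$ uniformly in time, and $\partial D(t)$ stays $C^3$-close to the unit sphere.*
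2. $\displaystyle\int\rho\,|u-(Q\Omega)\times y|^2dy\le C\varepsilon^2(1+t)^{-\frac{2\gamma-1}{\gamma-\theta}}$.
3. *There are limits $\eta_\infty,\Omega_\infty,\rho_\infty$ with*
$$\|\eta-\eta_\infty\|_{L^\infty(B)}+|\Omega-\Omega_\infty|+\|\rho^{\gamma-1}(t,Q\,\cdot)-\rho_\infty^{\gamma-1}\|_{L^\infty(\mathbb R^3)}\le C\varepsilon(1+t)^{-1/160}.$$
*The limit is a uniformly rotating star: $\rho_\infty^{\gamma-1}-\Gamma*\rho_\infty-\frac12|\Omega_\infty\times y|^2$ is constant on $\eta_\infty(B)$.*
4. *If the angular momentum is zero, then $Q\equiv I$ and $\rho_\infty=\bar\rho$.*
5. *For a.e. $t$, $\operatorname{ess\,lim}_{r\to1}\langle\mathbb Tn\rangle=0$. Thus $\mathbb S(\nabla u)$ annihilates the normal to $\partial D(t)$, even when the viscosity vanishes there.*

The numbers $200$ and $1/160$ are not optimized. Near the boundary, no second normal derivative of $X$ is assumed or claimed.

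### 1.4 The method

We start from the idea of Li, Wang and Xin [1] for the one-dimensional viscous Saint-Venant system. One keeps the degenerate equation in divergence form and makes weighted energy estimates only for derivatives tangent to the vacuum boundary. One then recovers normal derivatives from the equation, which also forces a hidden Neumann condition. Statement 5 is the analogue of their condition $u_x=0$.

Two obstacles arise for large times. The gas at depth $s$ relaxes only at rate $s^\kappa$, so $\|\nabla\eta_t\|_\infty$ can only be expected to decay like $1/t$. Also, without symmetry, particles need not return to their labels, so $\eta-x$ does not decay.

We construct a corrected enthalpy perturbation $\zeta$ for which every nonlinear term contains a dissipated factor (Section 5). The lowest energy then decays, while the highest grows slowly, as in the two-tier method of Guo and Tice [17]. An ODE along particle paths gives the borderline rate $1/t$. An ODE of this kind was used for radial flows in [2, 3].

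## 2. Tools

### 2.1 Calculus

We often suppress fixed factors $c(x)$ all of whose $Z$-derivatives are bounded. We have $[Z,\nabla]=c\nabla$. On vector fields we may let $R_i$ act as a Lie derivative. This gives equivalent norms and commutes with rotation-invariant operators.

The space $H^4(S^2)\subset C^2$ is an algebra. For $|I|+|I'|\le j$ and smooth $\Psi$ with $\Psi(0)=0$, the Moser and interpolation inequalities read
$$\begin{gathered}\|Z^If\,Z^{I'}h\|_0\lesssim\|f\|_\infty\|h\|_j+\|h\|_\infty\|f\|_j,\qquad \|\Psi(f)\|_j\le C(\|f\|_\infty)\|f\|_j,\\ \|f\|_8\lesssim\|f\|_0^{24/25}\|f\|_N^{1/25}.\end{gathered}\tag{2.1}$$
Their usual proofs use only integration by parts and Hölder's inequality. They therefore hold for any finite family of complete vector fields with bounded divergence with respect to a finite measure.

For $r\le3/4$, Sobolev embedding gives $\langle f\rangle_5\lesssim\|f\|_8$. Also $\langle f\rangle_5\lesssim\langle f\rangle^{3/4}\langle f\rangle_8^{1/4}$, and $\int_{1/2}^1\langle f\rangle_8^{1/2}dr\lesssim\|f\|_8^{1/2}$ because $b<3$. Hence
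$$\|\langle f\rangle_5\|_{L^2(0,1)}\lesssim|f|_*^{3/4}\|f\|_8^{1/4}+\|f\|_8 .\tag{2.2}$$
Integrating $\partial_rf$ and using $b<3$ again, there is $\beta_0<1$ such that
$$\langle f\rangle\lesssim s^{-\beta_0}\|f\|_{V_R}\qquad(r>1/2).\tag{2.3}$$
We also use the Hardy–Poincaré inequality
$$\inf_{c\in\mathbb R}\int w^\beta|f-c|^2\lesssim\int w^{\beta+2}|\nabla f|^2\qquad(\beta>-1).\tag{2.4}$$

### 2.2 The linear operators

Let $m=\alpha w^{\alpha-1}$ and $\mathcal X=L^2(m\,dx)$, with inner product $(\cdot,\cdot)$. Put
$$\mathcal Av=-\operatorname{div}(w^b\mathbb S(\nabla v)),\qquad \mathcal Tv=\frac{\operatorname{div}(\bar\rho v)}m=\frac w\alpha\operatorname{div}v+v\cdot\nabla w,\qquad \mathcal Kz=\Gamma*(mz).$$
Define
$$\|h\|_Y=\inf\{\|h_1\|_0+\|h_2\|_V:h=wh_1+h_2\}.$$
Then $\mathcal T:V\to Y$ is bounded, and $Y\subset\mathcal X$ by (2.4). For $z\in\mathcal X$ define $\mathcal T^*z\in V^*$ by $\langle\mathcal T^*z,\phi\rangle=(z,\mathcal T\phi)$. Thus $\mathcal T^*z=-\nabla(w^\alpha z)+z\nabla w^\alpha$. Set
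$$\|z\|_D=\|\mathcal T^*z\|_{V^*}+|(z,1)| .$$

The next two lemmas are versions of known facts: weighted Korn and Nečas inequalities, and linear stability (cf. [11]).

**Lemma 1.** *We have*
$$\|v\|_V^2\lesssim\langle\mathcal Av,v\rangle+\Big|\int\bar\rho v\Big|^2+\Big|\int\bar\rho\,x\times v\Big|^2,$$
$$\|w^{\alpha-b}z\|_0\lesssim\|z\|_D,\qquad |(z,h)|\lesssim\|z\|_D\|h\|_Y .$$

*Proof.* Take a Whitney cover of $B$ by balls $B_i$ on which $w\approx w_i$, with partition of unity $\varphi_i$. Given constants $c_i$, apply (2.4) to $\sum c_i\varphi_i$, whose gradient is $\sum(c_i-f)\nabla\varphi_i$. This gives
$$\inf_c\int w^\beta|f-c|^2\lesssim\sum_iw_i^\beta\int_{B_i}|f-c_i|^2.\tag{2.5}$$
Take $f=\nabla v$ and $\beta=b$, and use Korn's inequality on each $B_i$. Then $\|\nabla v-c\|_0\lesssim\|\nabla v+\nabla v^T\|_0$ for a constant skew matrix $c$. The first claim follows from this and (2.4).

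Next let $c_i$ be the mean of $z$ on $B_i$. Solve $\operatorname{div}\Psi_i=z-c_i$ with $\Psi_i\in H_0^1(B_i)$ and $\|\nabla\Psi_i\|_{L^2}\lesssim\|z-c_i\|_{L^2(B_i)}$. For any finite sum $\phi=\bar\rho^{-1}\sum w_i^{2\alpha-b}\Psi_i$,
$$\|\phi\|_V^2\lesssim\sum w_i^{2\alpha-b}\|z-c_i\|^2_{L^2(B_i)}=\langle\mathcal T^*z,\phi\rangle .$$
By (2.5), $\|w^{\alpha-b}(z-c)\|_0\lesssim\|\mathcal T^*z\|_{V^*}$ for some $c$. This controls $(z-c,wh_1)$.

A scalar $h_2\in V$ equals $\mathcal T((1-\chi_0)h_2n/w')+wh_1$ with $\|h_1\|_0\lesssim\|h_2\|_V$. Since $\mathcal T^*1=0$, we get $|(z-c,h)|\lesssim\|\mathcal T^*z\|_{V^*}\|h\|_Y$. Taking $h=1$ gives $|c|\lesssim\|z\|_D$. ∎

Since $H^1(B)$ embeds compactly in $\mathcal X$, the operator $\mathcal K$ maps $\mathcal X$ to $H^1(B)\subset Y$ and is compact and self-adjoint on $\mathcal X$. Also $\mathcal K\partial_iw=\partial_iw$. Let $\pi$ be the orthogonal projection onto $\mathcal X_1=\{1,\partial_1w,\partial_2w,\partial_3w\}^\perp$.

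**Lemma 2.** *The operator $\mathcal L=\pi(I-\mathcal K)$ is positive definite on $\mathcal X_1$, and $\mathcal L^{-1}\pi$ is bounded on $Y$.*

*Proof.* On spherical harmonics of degree $\ell$, $\mathcal K$ has a positive radial kernel proportional to $(2\ell+1)^{-1}r_<^\ell r_>^{-\ell-1}$. For $\ell=1$, the function $-w'>0$ is an eigenfunction with eigenvalue $1$. By Perron–Frobenius, this is the top eigenvalue and it is simple. Comparing kernels, the norm is at most $3/5$ for $\ell\ge2$.

A radial eigenfunction $z\in\mathcal X_1$ of $\pi\mathcal K$ with nonzero eigenvalue is bounded. Hence $z=\mathcal T(y(r)x)$ with $y$ and $wy'$ bounded. With $\bar p=P(w)$, we have $(\mathcal Kz,z)=4\pi\mathsf G\int\bar\rho^2r^2y^2$. Integration by parts and $-\Delta w=4\pi\mathsf G\bar\rho$ give Eddington's identity
$$((I-\mathcal K)z,z)=\int_B\gamma\bar p\,r^2y'^2+(3\gamma-4)\,r|\bar p'|\,y^2>0 .$$
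Compactness now gives positive definiteness. The last claim follows from $\mathcal L^{-1}=I+\pi\mathcal K\mathcal L^{-1}$. ∎

The map $\bar\rho v\mapsto\nabla\mathcal K\mathcal Tv$ and its iterated commutators with the fields $Z$ have order zero. Therefore
$$\|\mathcal K\mathcal Tv\|_{V^j}\lesssim\|v\|_j\lesssim\|v\|_{V^{j-1}}\qquad(j\ge1).\tag{2.6}$$

### 2.3 Gravity

**Lemma 3.** *Let $\eta=x+\xi$ with $|\nabla\xi|_*$ small, and let $g_\eta'v$ be the derivative of $g_\eta$ in the direction $v$. For $j\le N$,*
$$|g_\eta-\nabla w|_*\lesssim|\nabla\xi|_*,\qquad \|g_\eta-\nabla w\|_j\lesssim\|\nabla\xi\|_j,\qquad |g'_\eta v|_*\lesssim\|\langle\nabla v\rangle\|_{L^4(0,1)},$$
$$\|g'_xv\|_j\lesssim\|\nabla v\|_j,\qquad \|(g'_\eta-g'_x)v\|_j\lesssim|\nabla\xi|_*\|\nabla v\|_j+|\nabla v|_*\|\nabla\xi\|_j .$$
*The last term is absent when $j=0$.*

*Proof.* Put $\hat f=(f(x)-f(x'))/|x-x'|$ and $e=\hat x$. Then $\hat f=\int_0^1\nabla f(x_\tau)e\,d\tau$, where $x_\tau=x+\tau(x'-x)$. With $\mathcal I\varphi=\int|x-x'|^{-2}\varphi(x,x')\bar\rho(x')dx'$,
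$$g_\eta=\mathcal I[\nabla\Gamma(e+\hat\xi)],\qquad g'_\eta v=\mathcal I[\nabla^2\Gamma(e+\hat\xi)\hat v].$$

Let $\tilde Z=Z_x+Z_{x'}$. Then $\tilde Z\hat f=\widehat{Zf}-(e\cdot\hat Z)\hat f$ and $Z\mathcal I\varphi=\mathcal I(\tilde Z\varphi+c\varphi)$, where all $\tilde Z$-derivatives of $c$ and $e$ are bounded. The fields $\tilde Z$ have bounded divergence for the measure
$$d\vartheta=w(x)^b\bar\rho(x')|x-x'|^{-2}dx\,dx'.$$
Cauchy–Schwarz gives $\|\mathcal I\varphi\|_0\lesssim\|\varphi\|_{L^2(\vartheta)}$. Since $s$ is concave and $b\le\alpha$, we have $w(x)^b\bar\rho(x')\lesssim w(x_\tau)^b$. Changing variables to $(x_\tau,x-x')$ gives $\|\hat f\|_{L^2(\vartheta)}\lesssim\|\nabla f\|_0$. The $\|\cdot\|_j$ bounds now follow from (2.1) for $(\tilde Z,\vartheta)$.

For the other bounds, note that $\langle f\rangle(|x|)$ is equivalent to the norm of $O\mapsto f(Ox)$ in the algebra $H^4(SO(3))$. Replace $(x,x')$ by $(Ox,Ox')$ and take this norm under the integral. This gives the first bound, and also
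$$\langle g'_\eta v\rangle\lesssim\int_0^1\!\!\int_B\frac{\langle\nabla v\rangle(|x_\tau|)}{|x-x'|^2}dx'd\tau\lesssim\|\langle\nabla v\rangle\|_{L^4}\int_0^1\tau^{-3/4}d\tau .\qquad∎$$

### 2.4 Recovering the normal derivative

Put $\tau_i=r^{-2}\mathbf e_i\times x$. Then
$$\nabla=n\partial_r+\sum\tau_iR_i,\qquad \operatorname{div}G=r^{-2}\partial_r(r^2Gn)+\sum R_i(G\tau_i).\tag{2.7}$$
In particular, $\mathbb S(\nabla v)n=\mathbb A\partial_rv$ plus terms linear in $Rv$. Here $\mathbb A=\nu_1I+(\nu_1/3+\nu_2)n\otimes n$ is invertible.

**Lemma 4.** *Suppose $\bar\rho h=\operatorname{div}(w^bG)+\partial_r(w^bG_1)+w^bG_0$ in $\{r>1/2\}$, with everything extended by zero for $r>1$. Then for a.e. $s\in(0,1/2)$,*
$$\langle Gn+G_1\rangle\lesssim\int_0^s(s'/s)^b\big(\langle G\rangle_5+\langle G_0\rangle+\langle h\rangle\big)ds'.$$

*Proof.* By (2.7),
$$\partial_r\big(w^b(Gn+G_1)\big)=\bar\rho h-w^b\Big(G_0+\tfrac2rGn+\sum R_i(G\tau_i)\Big)$$
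across $r=1$. Integrate from outside, and use $\bar\rho\lesssim w^b$. ∎

## 3. Local existence

**Proposition 5.** *There is $M_0>0$ such that for each $\Lambda\ge1$ there is $\tau_0>0$ with the following property. Suppose $|\nabla X_0-I|_*\le M_0$ and*
$$\|X_0\|_{V^N}+\sum_{|I|\le N}\|Z^IX_1\|_{\mathcal H}+\|X_1\|_{V_R}+\|X_2\|_{\mathcal H_R}\le\Lambda .\tag{3.1}$$
*If $\tau\le\tau_0$ and $\sqrt\tau\,(\|X_1\|_{V^N}+|\nabla X_1|_*)\le1$, there is a unique solution on $[0,\tau]$.*

*Proof.* Let $\mathcal C$ be the set of $\tilde v$ with $\tilde v(0)=X_1$ and
$$\|\tilde v\|_{L^2V^N}+\|\tilde v_t\|_{L^2V_R}\le\Lambda_1,\qquad \big\||\nabla\tilde v|_*\big\|_{L^2(0,\tau)}\le1,$$
where $\Lambda_1\geq1$ is chosen below. This set contains the constant function $X_1$ and is closed in $L^2V$. Put $\tilde X=X_0+\int_0^t\tilde v$. For small $\tau$ we have $|\nabla\tilde X-I|_*\le2M_0$ and $\|\tilde X\|_{V^N}+\|\tilde v\|_{V_R}\lesssim\Lambda$.

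By Lions' theorem, solve
$$\bar\rho v_t+\mathcal Av=\operatorname{div}(w^bG)+w^bG_0,\qquad v(0)=X_1,$$
where $G=\tilde{\mathbb T}-\mathbb S(\nabla\tilde v)-w^{-b}P(\tilde W)\tilde A$ and $G_0=w^{\alpha-b}g_{\tilde X}$.

*Energy bounds.* Apply $Z^I$ for $|I|\le N$, and $R^I\partial_t$ for $|I|\le4$, using difference quotients. Rotations commute with the left side. The other commutators have lower order and compact support in $B$. The initial value of $v_t$ is $X_2$. The energy estimates, (2.1), the algebra property and Lemma 3 give
$$\|v\|_{L^2V^N}+\|v_t\|_{L^2V_R}+\|v_t\|_{C\mathcal H_R}\le C(\Lambda+M_0\Lambda_1).$$
This is at most $\Lambda_1$ if $CM_0\le\frac12$ and $\Lambda_1=2C\Lambda$.

*Lipschitz bound.* By Lemma 4, $y=\langle\nabla v\rangle$ satisfies, for $s<1/2$,
$$y(s)\lesssim|G|_*+|G_0|_*+\|v\|_{V^8}+\int_0^{1/2}\big(\langle G\rangle_5+\langle v_t\rangle\big)ds'+\int_0^{1/2}\min(1,s'/s)^b\langle\nabla v\rangle_5\,ds'.$$
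The right side is bounded if $b<1$, and is $O(1/s)$ otherwise. Insert $\langle\nabla v\rangle_5\lesssim y^{3/4}\langle\nabla v\rangle_8^{1/4}$, take the supremum and absorb.

If $b\ge1$, first multiply by $\min(1,s/\delta)$ to make the supremum finite, and let $\delta\to0$ afterwards. This weight passes inside the last integral, because it is nondecreasing and its quotient by $s^b$ is nonincreasing. With (2.2) we obtain
$$|\nabla v|_*\lesssim M_0|\nabla\tilde v|_*+1+\|G\|_8+\|v\|_{V^8}+\int_0^{1/2}\langle v_t\rangle ds .$$
All terms but the first tend to zero in $L^2(0,\tau)$ as $\tau\to0$, uniformly on $\mathcal C$. For $\|G\|_8$ and $\|v\|_{V^8}$, interpolate, using that $\|G\|_0$ and $\|v\|_V$ are bounded in time. By (2.3), the last term is at most $\delta\|v_t\|_{V_R}+C_\delta\|v_t\|_{\mathcal H_R}$ for every $\delta>0$. Hence $v\in\mathcal C$.

*Contraction.* The basic energy estimate and Lemma 3 show that $\tilde v\mapsto v$ has Lipschitz constant $C(M_0+\sqrt\tau)$ in $L^2V$. Its fixed point gives the solution. The same difference estimate gives uniqueness. ∎

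## 4. The unknowns and the bootstrap

### 4.1 The rotating frame

Testing (1.2) with $\mathbf e_i$ and $\mathbf e_i\times X$ shows that $\int\bar\rho X=0$ and that $L=\int\bar\rho X\times X_t$ is constant. Let $\mathbb I(X)=\int\bar\rho(|X|^2I-X\otimes X)$. We use Tisserand's frame, defined by
$$Q'y=(\mathbb I(X)^{-1}L)\times Qy,\qquad Q(0)=I.$$
Put $\eta=Q^TX=x+\xi$, $v=\eta_t$ and $\Omega=Q^T\mathbb I(X)^{-1}L$. Then $|\Omega|\lesssim\varepsilon$ and
$$\int\bar\rho v=\int\bar\rho\,\eta\times v=\int\bar\rho\,\eta\times v_t=0,\qquad (\mathbb I(\eta)\Omega)'+\Omega\times\mathbb I(\eta)\Omega=0 .\tag{4.1}$$
From now on $A,W,\mathbb T$ are computed from $\eta$. Put
$$g=g_\eta-\Omega\times(\Omega\times\eta),\qquad U=\int\Gamma(\eta(x)-\eta(x'))\bar\rho(x')dx'+\tfrac12|\Omega\times\eta|^2-c(t),$$
where $c(t)$ is fixed below. Then $\nabla U=\nabla\eta^Tg$, and (1.2) becomes
$$\bar\rho(v_t+2\Omega\times v+\Omega'\times\eta)=\operatorname{div}(w^b\mathbb T)+\Theta,\qquad \Theta=-\operatorname{div}(P(W)A)+W^\alpha A\nabla U.\tag{4.2}$$

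### 4.2 Deviations from equilibrium

Let $\sigma=W-U$. For $s<1/2$, integrate along rays to define
$$\Pi=P(W)-\int_0^sW^\alpha U_s\,ds',\qquad q=w^{-\alpha-1}\Pi .$$
Put $A_n=An$ and $A_i=A\tau_i$. The Piola identity $\operatorname{div}A=0$ and (2.7) give
$$r^{-2}\partial_r(r^2A_n)=-\sum R_iA_i,\qquad \Theta=-A_n\partial_r\Pi-\sum W^\alpha A_iR_i\sigma .\tag{4.3}$$
In particular, $A_n-n$ has Lipschitz norm $O(|\nabla\xi|_*)$ for $r>1/2$.

For $s<1/8$, where the only nonzero fields $Z$ are rotations, define
$$\psi=\frac2s\int_{s/2}^s\sigma\,ds',\qquad \psi_1=\frac{\sigma-\psi}s,\qquad \psi_2=\psi_s=\frac{2\sigma(s)-\sigma(s/2)-\psi(s)}s .$$
Let $H=U+\psi=W-s\psi_1$, and put
$$d_1=\frac{P(W)-P(H)}{w^\alpha}-s\psi_1,\qquad d_2=\frac{(H^\alpha-w^\alpha)\psi_2-(W^\alpha-H^\alpha)U_s}{(w^\alpha)_s}+s\psi_1 .$$
Fix a smooth radial $\chi$, supported in $\{s<1/8\}$ and equal to $1$ for $s\le1/16$. The corrected unknown is
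$$\zeta=\sigma-\chi d_2 .$$
The function $d_2$ does not depend on $c(t)$. We choose $c(t)$ so that $(\zeta,1)=0$.

### 4.3 The bootstrap assumption

Let $\iota=1/160$, and define
$$\mathfrak n=(1+ts^\kappa)^{-1-\iota},\qquad \mathfrak m=s^\kappa\mathfrak n+(1+t)^{-1-\iota}.$$
Uniformly in $s\in(0,1)$,
$$\mathfrak m\lesssim(1+t)^{-1},\qquad \int_0^\infty\mathfrak m\,dt\lesssim1,\qquad s^\kappa\mathfrak n\le s^{-\kappa\iota}(1+t)^{-1-\iota}.\tag{4.4}$$
Moreover $s^{\kappa\iota}\mathfrak m$ is increasing in $s$. Set
$$\mathcal D_j^2=\sum_{|I|\le j}\big(\|Z^Iv\|_V^2+\|Z^I\zeta\|_D^2\big),\qquad K=|\nabla v|_*+|w^{\alpha-b}\sigma|_*+\sup_{s<1/2}w^\kappa\langle q\rangle+\mathcal D_0,$$
$$\mu(t)=(1+t)K+\sup_{s<1}\frac{\langle\nabla v\rangle}{\mathfrak m}+\sup_{s<1/2}\frac{\langle q\rangle}{\mathfrak n}+(1+t)^{1+\iota}\|v_t\|_{V_R}.$$
Suprema in $s$ are essential suprema. For functions on $[0,T]$ write
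$$[h]^2=\sup_{t\le T}\frac1{1+t}\int_0^th^2 .$$
This norm obeys Hölder's inequality. For nonincreasing $\varphi\ge0$,
$$\int_0^T\varphi|h|\le[h]\Big(\varphi(0)+\int_0^\infty\varphi\Big).\tag{4.5}$$

Let $M=C_*\varepsilon$. We first choose $C_*$ large, and then $\varepsilon$ small, with $M^2\le\varepsilon$. Decrease $M_0$, if necessary, so that the quantities above are defined when $|\nabla\xi|_*\le M_0$. **Assume that on $[0,T]$**
$$|\nabla\xi|_*\le M_0,\qquad [\mu]\le M.\tag{4.6}$$
Implicit constants are independent of $C_*$ and $T$. We write $M_1$ for any bound of the form $CM\,C_*^{-a}$ with a fixed $a>0$. Our goal is to prove $[\mu]\le M_1$.

Integrating $\langle\nabla v\rangle\le\mathfrak m\mu$ in time and using (4.4) and (4.5) gives
$$|\nabla\xi|_*\lesssim M .\tag{4.7}$$

## 5. The structure of the nonlinearity

Put $F=M+\|\xi\|_{V^N}$.

**Proposition 6.** *For some function $c_1(t)$,*
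$$\bar\rho v_t+\mathcal Av-\mathcal T^*\zeta=f,\qquad \zeta_t+(I-\mathcal K)\mathcal Tv=\tilde f+c_1(t),\tag{5.1}$$
*where*
$$\|f\|_{V^*}+\|\tilde f\|_Y+|\Omega'|\lesssim M\mathcal D_0,\qquad \sum_{|I|\le N}\big(\|Z^If\|_{V^*}+\|Z^I\tilde f\|_Y\big)\lesssim M\mathcal D_N+KF.\tag{5.2}$$

We use three classes of functions, on $B$ or on a boundary shell:

- $a\in\mathfrak S$ if $|a|_*\lesssim M$ and $\|a\|_N\lesssim F$.
- $h\in\mathfrak D$ if $|h|_*\lesssim K$, $\|h\|_0\lesssim\mathcal D_0$ and $\|h\|_N\lesssim\mathcal D_N+KF$.
- $h\in\mathfrak N$ if $|h|_*\lesssim K$, $\|h\|_0\lesssim M\mathcal D_0$ and $\|h\|_N\lesssim M\mathcal D_N+KF$.

By (2.1), $\mathfrak S$ is stable under smooth maps vanishing at $0$, and $\mathfrak S\cdot\mathfrak D\subset\mathfrak N$. Call a distribution *negligible* if it satisfies the bounds on $f$ in (5.2). If $G,G_0\in\mathfrak N$, then $\operatorname{div}(w^bG)+w^bG_0$ is negligible.

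*Proof.* **Step 1: the basic quantities.** Clearly $v,\nabla v\in\mathfrak D$. By (4.7) and Lemma 3,
$$\xi,\quad\nabla\xi,\quad A-I,\quad W/w-1,\quad g-\nabla w,\quad\nabla(U-w)\quad\text{belong to }\mathfrak S .$$
Write $\sigma=(W-w)-(U-w)$. Then $\psi_1,\psi_2$ are obtained from $(W-w)/s$ and $(U-w)_s$ by dilations $s\mapsto\lambda s$, $\frac12\le\lambda\le1$, and averaging in $\lambda$. These operations commute with rotations and are bounded in our norms. Hence $\psi_i\in\mathfrak S$.

Taylor's formula gives
$$d_i=s(a_{i1}\psi_1+a_{i2}\psi_2),\qquad a_{ij}\in\mathfrak S,\tag{5.3}$$
where the $a_{ij}$ are smooth functions of $W/w-1$, $s\psi_1/w$ and $U_s/w_s-1$ that vanish at $0$. The normalization $(\zeta,1)=0$ now gives $U-w\in\mathfrak S$.

The functions $w^{\alpha-b}s\psi_i$ are obtained from $w^{\alpha-b}\sigma$ by the same operations. Therefore
$$\|w^{\alpha-b}\chi d_2\|_0\lesssim M\|w^{\alpha-b}\sigma\|_0,\qquad \|w^{\alpha-b}\chi d_2\|_N\lesssim M\|w^{\alpha-b}\sigma\|_N+KF .$$
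Lemma 1 gives $\|w^{\alpha-b}\zeta\|_j\lesssim\mathcal D_j$. By absorption,
$$w^{\alpha-b}\sigma\in\mathfrak D,\qquad w^{\alpha-b}d_i\in\mathfrak N .\tag{5.4}$$

Steps 2–5 show that $\Theta-\mathcal T^*\zeta$ is negligible. Fix a radial cutoff $\chi_1$, supported in $\{s<1/16\}$ and equal to $1$ near $s=0$.

**Step 2: the interior.** On the support of $1-\chi_1$, both $W$ and $U$ are bounded below, and
$$\Theta=-\operatorname{div}\big((P(W)-P(U))A\big)+(W^\alpha-U^\alpha)A\nabla U .$$
There, $\Theta-\mathcal T^*\zeta=\operatorname{div}(a\sigma)+a'\sigma+\mathcal T^*(\chi d_2)$ with $a,a'\in\mathfrak S$. By (5.4), $(1-\chi_1)(\Theta-\mathcal T^*\zeta)$ is negligible.

**Step 3: an identity near the boundary.** Let $s<1/16$. Since $H_s=U_s+\psi_2$ and $\sigma=\psi+s\psi_1$,
$$\Pi_s=(P(W)-P(H))_s+H^\alpha\psi_2-(W^\alpha-H^\alpha)U_s,$$
$$(w^\alpha\sigma)_s-(w^\alpha)_s\sigma=(w^\alpha s\psi_1)_s+w^\alpha\psi_2-(w^\alpha)_ss\psi_1 .$$
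The difference of the right sides is $(w^\alpha d_1)_s+(w^\alpha)_sd_2$. Substitute $\sigma=\zeta+d_2$ and integrate from $s=0$. This gives
$$\Pi=\Pi_0+w^\alpha d,\qquad \Pi_0=w^\alpha\zeta-\int_0^s(w^\alpha)_s\zeta\,ds',\qquad d=d_1+d_2 .\tag{5.5}$$
The correction in $\zeta$ has removed the term $(w^\alpha)_sd_2$, which Hardy's inequality does not control when $b\le1$.

We have $\mathcal T^*\zeta=-n\partial_r\Pi_0-\sum w^\alpha\tau_iR_i\zeta$. With (4.3), this yields
$$\mathcal T^*\zeta-\Theta=(A_n-n)\partial_r\Pi_0+A_n\partial_r(w^\alpha d)+\sum(W^\alpha A_i-w^\alpha\tau_i)R_i\sigma+\sum w^\alpha\tau_iR_id_2 .\tag{5.6}$$
In Steps 4 and 5, test functions are understood to be multiplied by $\chi_1$.

**Step 4: the last three terms of (5.6).** We claim that $w^bh\,Ra$ and $w^ba\,Rh$ are negligible if $a\in\mathfrak S$ and $h\in\mathfrak D$. Their sum $w^bR(ah)$ is negligible, so it suffices to treat the first.

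At order zero, use $\|Ra\|_\infty\lesssim M$. In $R^I(h\,Ra)$, consider first the term with all derivatives on $a$. Move one derivative onto $h$ and the test function. The result is bounded by $(\|h\|_\infty+\|Rh\|_\infty)\|a\|_N\lesssim KF$. Every other term is a product of derivatives of $Rh$ and $Ra$ of total order at most $N-1$, and (2.1) applies. This proves the claim.

By (5.4), the claim covers the third term of (5.6), and the fourth is negligible directly. The second term equals
$$\operatorname{div}(w^\alpha d\,A_n\otimes n)+w^\alpha d\sum R_iA_i,$$
so it is negligible too.

**Step 5: the first term of (5.6).** Put $h_0=w^{-b}\Pi_0$. By (5.5), $|h_0|_*\lesssim K$. We claim that on the shell
$$\|h_0\|_{N-1}\lesssim\mathcal D_N .\tag{5.7}$$
Given $\varphi\in L^2(w^b)$, write $\varphi=\varphi_0+\sum R_i\varphi_i$, where $\varphi_0=(1-\Delta_{S^2})^{-1}\varphi$ and $\varphi_i=-R_i\varphi_0$. The fields $\phi_i=r^{-2}n\int_s^{1/16}\varphi_i\,ds'$, extended by zero to the interior, satisfy $\|\phi_i\|_V\lesssim\|\varphi\|_0$. Integration by parts gives
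$$\int\Pi_0\varphi\,r^{-2}dx=\langle\mathcal T^*\zeta,\phi_0\rangle-\sum\langle\mathcal T^*R_i\zeta,\phi_i\rangle .$$
Applying this to $R^I\zeta$, $|I|\le N-1$, proves (5.7).

Now put $a=A_n-n$, and consider $R^{I'}a\;\partial_rR^I\Pi_0$ with $|I|+|I'|\le N$. If $|I'|=0$, its action on $\phi$ is $-\langle\mathcal T^*R^I\zeta,(a\cdot\phi)n\rangle$. Since $a$ has Lipschitz norm $O(M)$, this is $O(M\mathcal D_{|I|}\|\phi\|_V)$.

If $|I'|\ge1$, integrate by parts in $r$, and use (4.3) to replace $\partial_ra$ by tangential derivatives of elements of $\mathfrak S$. We must bound integrals of the forms
$$\int w^bR^Ih_0\,R^{I'}a'\,(\phi,\nabla\phi),\qquad \int w^bR^Ih_0\,R^{I'}Ra'\,\phi,\qquad a'\in\mathfrak S .$$
For the first, apply (2.1) at order $N-1$ to $h_0$ and $Ra'$. For the second with $|I|\ge1$, apply it at order $N-2$ to $Rh_0$ and $R^2a'$. For the second with $|I|=0$, move one rotation onto $h_0\phi$. In each case (5.7) gives the bound $(M\mathcal D_N+KF)\|\phi\|_V$.

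Thus $\Theta-\mathcal T^*\zeta$ is negligible.

**Step 6: the bounds on $\Omega'$ and $f$.** Test (4.2) with $\mathbf e_i\times\eta$. The viscous term vanishes, and so does the $v_t$ term, by (4.1). Since $\mathcal T(\mathbf e_i\times x)=0$,
$$|\Omega'|\lesssim\sum_i|\langle\mathcal T^*\zeta,\mathbf e_i\times\xi\rangle|+M\mathcal D_0\lesssim M\mathcal D_0 .$$
Hence $\Omega'\times\eta$, $\Omega\times v$ and $\mathbb T-\mathbb S(\nabla v)$ lie in $\mathfrak N$. So $f$ is negligible.

**Step 7: the bounds on $\tilde f$.** We have $W_t+\frac w\alpha\operatorname{div}v\in w\mathfrak N$. By Lemma 3 and Step 6, $g_t\in\mathfrak D$ and $g_t-g'_xv\in\mathfrak N$. Therefore
$$\nabla\big(U_t-v\cdot\nabla w+\mathcal K\mathcal Tv\big)=\nabla v^T(g-\nabla w)+\nabla\xi^Tg_t+(g_t-g_x'v)\in\mathfrak N .$$
As in Step 1, $\partial_t\psi_i$ and $\partial_ta_{ij}$ lie in $\mathfrak D$. So $\chi\partial_td_2\in w\mathfrak N$ by (5.3).

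Thus $\zeta_t+(I-\mathcal K)\mathcal Tv=wh_1+h_2$ with $h_1,\nabla h_2\in\mathfrak N$. Subtracting a constant from $h_2$ and using (2.4) finishes the proof. ∎

## 6. Energy estimates

### 6.1 Decay at the lowest order

Let $z=\pi\zeta$. Testing the first equation of (5.1) with $\mathbf e_i$ gives $(\zeta,\partial_iw)=-\langle f,\mathbf e_i\rangle$. So $\zeta-z$ is a combination of the $\partial_iw$ with coefficients $O(M\mathcal D_0)$. Hence
$$\bar\rho v_t+\mathcal Av-\mathcal T^*z=f_0,\qquad z_t+\mathcal L\pi\mathcal Tv=\pi\tilde f,\qquad \|f_0\|_{V^*}\lesssim M\mathcal D_0 .$$
Let $\mathcal Bz\in V$ be the Riesz representative of $\mathcal T^*z$. For a small fixed $\delta_0>0$ put
$$E_0=\|v\|_{\mathcal H}^2+(\mathcal L^{-1}z,z)-\delta_0(v,\mathcal Bz)_{\mathcal H}\approx\|v\|_{\mathcal H}^2+\|z\|_{\mathcal X}^2 .$$
Then
$$\begin{aligned}E_0'={}&-2\langle\mathcal Av,v\rangle+2\langle f_0,v\rangle+2(z,\mathcal L^{-1}\pi\tilde f)\\&-\delta_0\big(\|\mathcal T^*z\|_{V^*}^2+\langle f_0-\mathcal Av,\mathcal Bz\rangle+(v,\mathcal Bz_t)_{\mathcal H}\big).\end{aligned}$$
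By (4.1), (4.7) and Lemma 1, $\langle\mathcal Av,v\rangle\gtrsim\|v\|_V^2$. By Lemmas 1 and 2, the third term is $O(M\mathcal D_0^2)$. Also $\|\mathcal Bz_t\|_V\lesssim\|z_t\|_{\mathcal X}\lesssim\|v\|_V+M\mathcal D_0$. Hence
$$E_0'+c\,\mathcal D_0^2\le0,\qquad E_0(0)\lesssim\varepsilon^2 .\tag{6.1}$$

By Step 1 of Section 5, $\zeta$ oscillates by $O(M\delta)$ on each ray segment $0<s<2\delta$. Comparing with its values on $\delta<s<2\delta$, we get for $\delta<1/4$
$$\|\zeta\|_{\mathcal X}^2\lesssim M^2\delta^{\alpha+2}+\int_{s>\delta}w^{\alpha-1}\zeta^2\lesssim M^2\delta^{\alpha+2}+\delta^{-\kappa}\|w^{\alpha-b}\zeta\|_0^2 .$$
So $E_0\lesssim M^2\delta^{\alpha+2}+\delta^{-\kappa}\mathcal D_0^2$. Take $\delta$ to be a small multiple of $(E_0/M^2)^{1/(\alpha+2)}$. Then $\mathcal D_0^2\gtrsim E_0(E_0/M^2)^{\kappa/(\alpha+2)}$, and (6.1) gives
$$E_0\lesssim\min\{\varepsilon^2,M^2(1+t)^{-\lambda_0}\},\qquad \lambda_0=\frac{\alpha+2}\kappa=\frac{2\gamma-1}{\gamma-\theta}>\frac54 .\tag{6.2}$$
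In particular $\int_t^T\mathcal D_0^2\lesssim\varepsilon^{2/25}M^{48/25}(1+t)^{-6/5}$. Summing over dyadic intervals,
$$[(1+t)^{11/10}\mathcal D_0]\le M_1 .\tag{6.3}$$

### 6.2 Slow growth at the highest order

Let $1\le j=|I|\le N$. Apply $\bar\rho Z^I\bar\rho^{-1}$ to the first equation of (5.1), and $Z^I$ to the second. Rotations commute with $\mathcal A,\mathcal T,\mathcal T^*$. The other commutators have compact support in $B$ and contain fewer fields $Z$. They are $O(\mathcal D_{j-1})$ in $V^*$ and $Y$ respectively. By (2.6), so is $Z^I\mathcal K\mathcal Tv$. Moreover
$$\|Z^Iv\|_0+|(Z^I\zeta,1)|\lesssim\mathcal D_{j-1}.$$
The computation of §6.1, with $\mathcal L$ and $\pi$ replaced by the identity, gives energies $E_I\approx\|Z^Iv\|_{\mathcal H}^2+\|Z^I\zeta\|_{\mathcal X}^2$ such that
$$E_I'+c\big(\|Z^Iv\|_V^2+\|Z^I\zeta\|_D^2\big)\lesssim\mathcal D_{j-1}^2+(M\mathcal D_N+KF)^2 .$$
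Add these to (6.1), with fixed weights that decrease rapidly in $j$. The total energy $E$ satisfies
$$E'+c\,\mathcal D_N^2\lesssim K^2F^2,\qquad E(0)\lesssim M^2.$$

Let $y=M^2+E+\int_0^t\mathcal D_N^2$. Since $\xi_t=v$, we have $F^2\lesssim(1+t)y$. By (4.6),
$$\int_0^t(1+\tau)K^2d\tau\le\int_0^t\frac{\mu^2}{1+\tau}d\tau\lesssim M^2\big(1+\log(1+t)\big).$$
Gronwall's inequality gives $y\lesssim M^2(1+t)^{CM^2}$. In particular,
$$E\lesssim M^2(1+t),\qquad F\lesssim M(1+t),\qquad [\mathcal D_N+KF]\lesssim M.\tag{6.4}$$

### 6.3 Integrable decay at intermediate orders

Put
$$\mathcal D_*=\mathcal D_0^{24/25}(\mathcal D_N+KF)^{1/25},\qquad \mathcal W=\mathcal D_*+K^{7/8}\mathcal D_*^{1/8}.$$
By (4.6), (6.3), (6.4) and Hölder's inequality,
$$[(1+t)^{21/20}\mathcal D_*]+[(1+t)^{1+\iota}\mathcal W]\le M_1 .\tag{6.5}$$
By (2.1) and (2.2), every $h\in\mathfrak D$ satisfies
$$\|h\|_8+\sup_{r\le3/4}\langle h\rangle_5\lesssim\mathcal D_*,\qquad \|\langle h\rangle_5\|_{L^2(0,1)}\lesssim K^{3/4}\mathcal D_*^{1/4}+\mathcal D_*\lesssim\mathcal W .\tag{6.6}$$
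This has three consequences:
$$\sup_r\langle v\rangle_5\lesssim\mathcal W,\qquad |g_t|_*\lesssim\mathcal W,\qquad \|\langle\nabla\xi\rangle_5\|_{L^2(0,1)}\lesssim M.\tag{6.7}$$
For the first, integrate $\partial_rv$ from the interior. For the second, use Lemma 3 and $\|\langle\nabla v\rangle\|_{L^4}\le K^{1/2}\|\langle\nabla v\rangle\|_{L^2}^{1/2}$. For the third, integrate (6.6) with $h=\nabla v$ in time.

### 6.4 The acceleration

We first note that
$$\|v(t)\|_{V_R}\lesssim M(1+t)^{-\iota}.\tag{6.8}$$
For $t\le2$, integrate $v_t$ from $0$. For $t\ge2$, bound $\|v(t)\|_{V_R}$ by its average over $[t/2,t]$ plus $\int_{t/2}^t\|v_t\|_{V_R}$. In both cases (4.6) gives (6.8).

Differentiating the last equation of (4.1) gives $|\Omega''|\lesssim M(\|v_t\|_{\mathcal H}+\mathcal D_0)$. Now differentiate (4.2) in time, using $W^\alpha A\nabla U=\bar\rho g$. We get
$$\bar\rho v_{tt}+\mathcal Av_t=\operatorname{div}(w^bG)+w^bG_0,$$
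where, by the algebra property and (6.7),
$$\sum_{|I|\le4}\big(\|R^IG\|_0+\|R^IG_0\|_0\big)\lesssim M\|v_t\|_{V_R}+K\|v\|_{V_R}+\mathcal W .$$
Lie derivatives along rotations preserve the space of rigid motions. So by (4.1), the moments of $R^Iv_t$ that occur in Lemma 1 are $O(M\|v_t\|_0)$. The energy estimate and (6.8) give
$$\frac d{dt}\|v_t\|_{\mathcal H_R}^2+c\|v_t\|_{V_R}^2\lesssim\mathcal W^2+M^2(1+t)^{-2-2\iota}\mu^2 .$$
Multiply by $(t_0+t)^{2+2\iota}$, with $t_0$ so large that the derivative of this weight is absorbed. Since $\|v_t(0)\|_{\mathcal H_R}\lesssim\varepsilon$, we obtain
$$[(1+t)^{1+\iota}\|v_t\|_{V_R}]+\sup_{t\le T}\|v_t\|_{\mathcal H_R}\le M_1 .\tag{6.9}$$

## 7. Pointwise estimates

Put
$$\mu_1=(1+t)^{1+\iota}\big(\mathcal W+\|v_t\|_{V_R}\big)+M\mu .$$
By (6.5) and (6.9), $[\mu_1]\le M_1$. Let $s<1/2$.

**The normal derivative.** By (4.2) and (4.3), Lemma 4 applies with $h=v_t$, $G=\mathbb T$, $G_1=-w^\kappa qA_n$ and
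$$G_0=w^\kappa q\,\partial_rA_n-\sum w^{-b}W^\alpha A_iR_i\sigma-w^{\alpha-b}(2\Omega\times v+\Omega'\times\eta).$$
We have $\langle\partial_rA_n\rangle\lesssim\langle\nabla\xi\rangle_5$. By (4.4), (6.7) and $\kappa\iota<1/2$,
$$\int\langle w^\kappa q\,\partial_rA_n\rangle\,ds\lesssim M\mu(1+t)^{-1-\iota}.$$
The other terms are controlled by (6.6) and (2.3). Hence
$$\langle\mathbb Tn-w^\kappa qA_n\rangle\lesssim\int_0^s\big(\langle\mathbb T\rangle_5+\langle G_0\rangle+\langle v_t\rangle\big)ds'\lesssim(1+t)^{-1-\iota}\mu_1 .\tag{7.1}$$
The terms $\mathbb T-\mathbb S(\nabla v)$ and $w^\kappa q(A_n-n)$ are $O(M\mu\mathfrak m)$ in $\langle\cdot\rangle$, and $\langle Rv\rangle\lesssim\mathcal W$. Inverting $\mathbb A$, with $\nu=\frac43\nu_1+\nu_2$, we get
$$\langle\partial_rv-\nu^{-1}w^\kappa q\,n\rangle\lesssim\mathfrak m\mu_1 .\tag{7.2}$$

**The relaxation equation.** Write $a$ for various elements of $\mathfrak S$. Since $W^\alpha\partial_rU=w^\alpha J^{-1}g\cdot\partial_r\eta$,
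$$\partial_tP(W)=w^{\alpha+1}\big(-\alpha^{-1}\operatorname{div}v+a\nabla v\big),$$
$$\partial_t(W^\alpha\partial_rU)=w^\alpha\big(w'(r)(n\cdot\partial_rv-\operatorname{div}v)+a\nabla v+J^{-1}g_t\cdot\partial_r\eta\big).$$
The difference $n\cdot\partial_rv-\operatorname{div}v$ contains only tangential derivatives. By (6.7), the last bracket is therefore $O(\mathfrak m\mu_1)$ in $\langle\cdot\rangle$. Since $s^{\kappa\iota}\mathfrak m$ is increasing,
$$s^{-\alpha-1}\int_0^ss'^\alpha\,\mathfrak m\,ds'\lesssim\mathfrak m .$$
Thus $\langle q_t+\alpha^{-1}n\cdot\partial_rv\rangle\lesssim\mathfrak m\mu_1$. Together with (7.2), this gives
$$\Big\langle q_t+\frac{w^\kappa}{\alpha\nu}\,q\Big\rangle\lesssim\mathfrak m\mu_1,\qquad \langle q(0)\rangle\lesssim\varepsilon .\tag{7.3}$$

Let $\mu_1^*(t)=\sup_{0<h\le t}h^{-1}\int_{t-h}^t\mu_1$. The Hardy–Littlewood theorem gives $[\mu_1^*]\lesssim[\mu_1]$. Apply Duhamel's formula to (7.3).

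- By (4.5), the data and the interval $[0,t/2]$ contribute at most $Ce^{-cts^\kappa}(\varepsilon+[\mu_1])$.
- The interval $[t/2,t]$ contributes at most $C\mathfrak m\min(t,s^{-\kappa})\mu_1^*\lesssim\mathfrak n\mu_1^*$.

Put $\mu_2=\varepsilon+[\mu_1]+\mu_1+\mu_1^*$, so that $[\mu_2]\le M_1$. Using (7.2), and (6.6) in the interior, we conclude that
$$\langle q\rangle\lesssim\mathfrak n\mu_2\quad(s<1/2),\qquad \langle\nabla v\rangle\lesssim\mathfrak m\mu_2\quad(s<1).\tag{7.4}$$

**The bound on $\sigma$.** Define $H_1$ by $P(H_1)=P(W)-\Pi=\int_0^sW^\alpha U_s\,ds'$. By (4.7), $\langle q\rangle\lesssim M$. Hence $H_1/w$ is close to $1$ and $\langle W-H_1\rangle\lesssim s\langle q\rangle$. Moreover
$$(H_1-U)_s=\big((W/H_1)^\alpha-1\big)U_s,$$
so $\langle(H_1-U)_s\rangle\lesssim\langle q\rangle$.

Write $\sigma=(W-H_1)+(H_1-U)$, and integrate the second part from the region $1/4<s<1/2$, where (6.6) applies. Since $\alpha-b=\kappa-1\ge0$,
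$$w^{\alpha-b}\langle\sigma\rangle\lesssim\mu_2\Big(\mathfrak m+\int_0^1s'^{\kappa-1}\mathfrak n\,ds'\Big)\lesssim\frac{\mu_2}{1+t}.$$
For $s\ge1/4$ the same bound follows from (6.6).

Combining this with (7.4), (6.9) and $\mathcal D_0\le\mathcal D_*$, we obtain
$$[\mu]\le M_1 .\tag{7.5}$$

## 8. Proof of the Theorem

**Global existence.** Fix $C_*$ so large that $M_1\le M/2$ in (7.5). Then take $\varepsilon$ so small that all the absorptions above are valid and (4.7) gives $|\nabla\xi|_*\le M_0/2$.

For a solution, $\mu$ is locally square integrable. So $[\mu]$ is continuous in $T$ and tends to $0$ as $T\to0$. By continuity, (4.6) holds on the whole maximal interval $[0,T_*)$ of the solution from Proposition 5.

Suppose $T_*<\infty$. By (6.4), (6.8) and (6.9), the data $Q(t)^T(X,X_t)(t)$ satisfy (3.1) with one $\Lambda$ for all $t<T_*$. The function $(\|X_t\|_{V^N}+|\nabla X_t|_*)^2$ is integrable on $(0,T_*)$. So there are times $t_k\to T_*$ at which its product with $T_*-t_k$ tends to zero. For large $k$, Proposition 5 applies at $t_k$ with $\tau=2(T_*-t_k)$. This extends the solution past $T_*$, a contradiction.

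Uniqueness follows from local uniqueness, applied after a fixed rotation.

**Statements 1, 2 and 5.** Statement 1 follows from (4.7) and $H^5(S^2)\subset C^3$. Statement 2 is (6.2), since its left side equals $\|v\|_{\mathcal H}^2$. Statement 5 follows by letting $s\to0$ in the first inequality of (7.1).

**Statement 3.** By (4.4), $|W_t|\lesssim s\mathfrak m\mu\lesssim(1+t)^{-1-\iota}\mu$. By (5.2) and (6.7), $\|v\|_\infty+|\Omega'|\lesssim\mathcal W$. So (4.5) and (6.5) show that $\eta$, $\Omega$ and $W$ converge uniformly, at rate $M(1+t)^{-\iota}$. Since $\int\mathfrak m\mu\,dt\lesssim M$, the gradient $\nabla\eta$ also converges almost everywhere.

Let $\rho_\infty$ be the push-forward of $\bar\rho$ by the bi-Lipschitz map $\eta_\infty$. Then $W_\infty=\rho_\infty^{\gamma-1}\circ\eta_\infty$. By (5.4) and (6.3), $\|w^{\alpha-b}\sigma\|_0\to0$ along a sequence of times. This gives the equilibrium equation.

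In particular $\rho_\infty^{\gamma-1}$ is Lipschitz on $\mathbb R^3$. The densities $\rho^{\gamma-1}(t,\cdot)$ are uniformly comparable to the distance to the boundary. The uniform convergence of $W$ and $\eta$ therefore gives the stated convergence in Eulerian variables.

**Statement 4.** If $L=0$, then $\Omega\equiv0$ and $Q\equiv I$, and
$$\nabla p(\rho_\infty)=\rho_\infty\nabla\Gamma*\rho_\infty .$$
A nonnegative solution in $L^1\cap L^\infty$ of this equation with $\rho_\infty^\gamma\in H^1_{\rm loc}$ is radial up to translation [18, Theorem 2.2]. Here the centre of mass is $0$, so $\rho_\infty$ is radial.

By uniqueness for the Lane–Emden ODE, $\rho_\infty^{\gamma-1}(y)=\lambda w(\lambda^{(\alpha-1)/2}y)$ on its support, for some $\lambda>0$. Its mass is $\lambda^{(3-\alpha)/2}$ times that of $\bar\rho$. Mass is conserved and $\alpha\ne3$, so $\lambda=1$. ∎
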